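\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\Kh}{\widehat{K}}
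\newcommand{\alh}{\widehat{\alpha}}
\newcommand{\pih}{\widehat{\pi}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\diss}{\mathrm{diss}}
\newcommand{\Isom}{\operatorname{Isom}}

\begin{document}

\begin{center}
{\LARGE\bf The Krieger type of nonsingular Gaussian actions}

\bigskip

Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We determine the Krieger type of the nonsingular Gaussian action $\alh^t$ for every affine isometric action $\al$ on a real Hilbert space and every $t>0$. Below the critical parameter, where Marrakchi and Vaes obtained type $\III$, the action is always of stable type $\III_1$. This confirms a prediction of Arano, Isono and Marrakchi. At the critical parameter, the action is semifinite, of type $\III_1$ or of type $\III_0$, and we construct an ergodic example of type $\III_0$. The same method proves the conjecture of Lema\'nczyk, Lesigne and Skrenty that a Gaussian cocycle over an ergodic Gaussian transformation is either a coboundary or ergodic.
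\end{abstract}

\section{Introduction}

Let $\al : G \actson H : \al_g(\xi)=\pi(g)\xi+c_g$ be an affine isometric action of a group on a real Hilbert space. Arano, Isono and Marrakchi \cite{AIM19} associated with $\al$ a nonsingular action $\alh$ on the Gaussian probability space $(\Hh,\mu)$. Multiplying the cocycle $c$ by $t>0$ produces a family of actions $\alh^t$. When $G$ is locally compact, these are conservative below a threshold $t_\diss(\al)$ and dissipative above it.

This article is about the \emph{Krieger type} of $\alh^t$. The Maharam extension of a nonsingular action $G\actson (X,\mu)$ is the action on $X\times\R$ given by
$$g\cdot(x,r)=\Bigl(gx,\ r+\log\frac{\rd(g^{-1}\mu)}{\rd\mu}(x)\Bigr),$$
and the \emph{associated flow} is the action of $\R$ on $L^\infty(X\times\R)^G$ by translation. We use the following terms without assuming ergodicity. The action is \emph{semifinite} if it preserves a $\sigma$-finite measure equivalent to $\mu$, and of \emph{type $\III$} if it preserves no nonzero absolutely continuous $\sigma$-finite measure. It is of \emph{type $\III_1$} if the associated flow is trivial, and of \emph{stable type $\III_1$} if this remains true for its product with any probability measure preserving (pmp) action. It is of \emph{type $\III_0$} if it is of type $\III$ and the associated flow is essentially free.

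When $\pi$ is mixing and $\al$ has no fixed point, \cite[Theorem C]{AIM19} gives type $\III_0$ or $\III_1$ for $t<t_\diss(\al)/\sqrt2$. Its authors expected type $\III_1$ for all $t<t_\diss(\al)$, and proved this for actions on trees and for evanescent actions. Danilenko and Lema\'nczyk \cite{DL20} treated $G=\Z$ with $\pi$ mildly mixing. The most general result is due to Marrakchi and Vaes \cite[Theorem B and Corollary 4.3]{MV20}: for every $\al$, there is a $t_c\in[0,+\infty]$ such that $\alh^t$ is semifinite for $t>t_c$, and of type $\III$, with an associated flow without nonzero eigenvalues, for $t<t_c$. They obtained type $\III_1$ under various additional hypotheses. This left open whether type $\III_0$ can occur, and what happens at $t=t_c$.

We answer both questions. Denote by $K\subset H$ the set of points $x$ such that every bounded subset of the orbit $\al(G)x$ is relatively compact. If $K\neq\emptyset$, it is a closed invariant affine subspace, and the closure $\cG$ of $\al(G)|_K$ in $\Isom(K)$ is a locally compact group acting properly on $K$ (Lemma \ref{lem.K}). We write $\gamma:\cG\actson K$ for this action.

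\begin{letterthm}\label{thm.main}
Let $\al : G\actson H$ be an affine isometric action of any group. If $K=\emptyset$, then $\alh^t$ is of stable type $\III_1$ for all $t>0$. If $K\neq\emptyset$, then for each $t>0$, exactly one of the following holds.
\begin{enumerate}
\item The Maharam extension of $\widehat\gamma^t$ is conservative, and $\alh^t$ is of stable type $\III_1$.
\item The action $\widehat\gamma^t$ is dissipative, and $\alh^t$ is semifinite.
\item The action $\widehat\gamma^t$ is conservative, its Maharam extension is dissipative, and $\alh^t$ is of type $\III_0$.
\end{enumerate}
Case 1 holds for all $t<t_\diss(\gamma)$ and case 2 for all $t>t_\diss(\gamma)$. Case 3 requires that $t=t_\diss(\gamma)$ and that $\cG$ is not unimodular.
\end{letterthm}

So throughout the range $0<t<t_c$, type $\III$ improves to stable type $\III_1$ without any hypothesis. One might hope that every nonsingular Gaussian action is semifinite or of type $\III_1$. This is false, and the third case cannot be removed.

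\begin{letterthm}\label{thm.III0}
There is an affine isometric action $\al$ of a countable metabelian group such that $\alh$ is ergodic and of type $\III_0$.
\end{letterthm}

Case 3 may look surprising. Maharam's theorem, by which conservative actions have a conservative Maharam extension, is sometimes stated for all locally compact groups; see \cite[Theorem D]{AP24} and the proof of \cite[Theorem 4.1]{MV20}. For the extension defined above, it fails without unimodularity: the $ax+b$ group acts conservatively on $\R$, while the Maharam extension is simply transitive. We do not use either of these two theorems. The conclusion of \cite[Theorem 4.1]{MV20} follows from Theorem \ref{thm.proper} below.

For ergodic actions, we obtain the following classification.

\begin{lettercor}\label{cor.ergodic}
Assume that $\alh$ is ergodic. Then $\alh$ is semifinite if and only if $\al$ has a nonempty finite dimensional invariant affine subspace. Otherwise, $\alh$ is of type $\III_1$ or $\III_0$. Type $\III_0$ is impossible if $G$ is nilpotent, or if $\al$ is a proper action of a unimodular locally compact group.
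\end{lettercor}

The next corollary is the statement expected in \cite{AIM19}. For groups acting on proper metric spaces of negative type, it extends the range $t<\sqrt{\delta(G)}$ of \cite[Theorem D]{MV20} up to the critical value.

\begin{lettercor}\label{cor.mixing}
Let $\al$ be a continuous affine isometric action of a locally compact group, without fixed point and with mixing linear part. Then $\alh^t$ is weakly mixing and of stable type $\III_1$ for all $0<t<t_\diss(\al)$.
\end{lettercor}

Our method also applies to the infinite measure preserving skew product
$$\be : G\actson \Hh\times\R : \be_g(\om,r)=\bigl(\pih(g)\om,\ r+\langle\om,c_{g^{-1}}\rangle\bigr).$$
Lema\'nczyk, Lesigne and Skrenty \cite{LLS01} conjectured that $\be$ is ergodic whenever $G=\Z$, $\pi$ is weakly mixing and $c$ is not a coboundary. This was proven for mixing $\pi$ in \cite[Theorem 9.1]{MV20} and for mildly mixing $\pi$ in \cite[Theorem 0.1]{DL20}. We prove the full conjecture, for all finitely generated groups.

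\begin{letterthm}\label{thm.skew}
Let $\al: G\actson H$ be an affine isometric action with weakly mixing linear part. The following are equivalent.
\begin{enumerate}
\item The action $\be$ is not ergodic.
\item The action $\be$ is not weakly mixing.
\item We have $K\neq\emptyset$, the group $\cG$ is an increasing union of compact open subgroups, and the skew product associated with $\gamma$ is dissipative.
\end{enumerate}
In particular, if $G$ is finitely generated and $c$ is not a coboundary, then $\be$ is weakly mixing.
\end{letterthm}

The main tool is a shearing argument in the spirit of \cite{Rat83}, given in Section \ref{sec.shear}. Like the rotation trick of \cite{AIM19,MV20}, it uses the rotations of $H\oplus H$. The new point is to let the angle depend on the group element. A rotation by an angle of order $\|c_g\|^{-1}$ hardly moves $\om$ or $g\om$, but changes the logarithmic Radon--Nikodym cocycle by an amount of order $1$. The critical parameter is handled by a zero-one law, which comes from the log-concavity of Gaussian measures. We do not settle whether, for mixing $\pi$, a conservative $\alh^t$ must be ergodic at $t=t_\diss(\al)$.

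\section{Notations and preliminaries}

Hilbert spaces are separable, measure spaces are standard, and null sets are neglected. Locally compact groups are second countable and their actions are continuous.

\subsection{Gaussian actions}

We identify $H=\ell^2(I)$ and realize $\Hh=\R^I$, with $\mu$ the product of standard Gaussian measures. For $\xi\in H$, the series $\langle\om,\xi\rangle=\sum_i\om_i\xi_i$ converges on a conull linear subspace. The translate $\mu_\xi$ of $\mu$ by $\xi$ satisfies
$$\rd\mu_\xi=e^{\ell_\xi}\,\rd\mu\quad\text{where}\quad \ell_\xi(\om)=\langle\om,\xi\rangle-\tfrac12\|\xi\|^2 .$$
The functions $e^{\ell_\xi}$ are total in $L^2(\Hh,\mu)$, and $\|e^{\ell_\xi}\|_2=e^{\|\xi\|^2/2}$. The pmp transformation $\pih(g)$ is defined by $\langle\pih(g)\om,\xi\rangle=\langle\om,\pi(g)^{-1}\xi\rangle$ and is linear on a conull subspace. We have $\alh^t_g(\om)=\pih(g)\om+tc_g$. We often write $gx$ for $\al_g(x)$.

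\subsection{A family of skew products}\label{sec.family}

Fix $t\in\{0,1\}$, a homomorphism $\chi:G\to\R$ and a pmp action $G\actson(Y,\eta)$. Let $G$ act on $X=\Hh\times Y$ by $g(\om,y)=(\pih(g)\om+tc_g,gy)$, and on $X\times\R$ by
\begin{equation}\label{eq.family}
g(x,r)=(gx,\ r+\Om(g,\om)),\qquad \Om(g,\om)=\langle\om,c_{g^{-1}}\rangle-\tfrac t2\|c_g\|^2+\chi(g),
\end{equation}
where $x=(\om,y)$. Unless stated otherwise, $\chi=0$. Then \eqref{eq.family} preserves $m=\mu\times\eta\times e^{-tr}\rd r$. For $t=0$, it is the product of $\be$ and $G \actson Y$. For $t=1$, it is the Maharam extension of $G\actson X$, and
\begin{equation}\label{eq.ell}
\Om(g,\om)=\ell_{c_{g^{-1}}}(\om),\qquad \ell_{g\xi}(g\om)=\ell_\xi(\om)-\Om(g,\om)\quad\text{for } \xi\in H.
\end{equation}
Moving the origin of $H$ to a point $\xi$ changes $\|c_g\|$ by a bounded amount and conjugates \eqref{eq.family} by $(\om,y,r)\mapsto(\om-t\xi,y,r+\langle\om,\xi\rangle)$. So the choice of origin is irrelevant.

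\subsection{Return sets and the Hopf decomposition}

For any nonsingular action of $G$, the \emph{return set} of a non-null set $A$ consists of the $g\in G$ for which $gA\cap A$ is non-null. We say that $A$ has \emph{bounded returns} if $A$ is non-null and $\|c_g\|$ is bounded on its return set.

Let $\cG\actson(Z,m)$ be a nonsingular action of a locally compact group. Throughout, $\lambda$ is a \emph{right} Haar measure. We use the following standard facts; see \cite[Theorems A and B]{AP24}. For a finite measure $\nu\sim m$, the \emph{dissipative part}
\begin{equation}\label{eq.hopf}
D=\Bigl\{z\in Z\Bigm|\int_\cG\frac{\rd(g\nu)}{\rd m}(z)\,\rd\lambda(g)<\infty\Bigr\}
\end{equation}
is invariant and does not depend on $\nu$. Every non-null subset of $D$ contains a non-null set with relatively compact return set. The action is \emph{dissipative} if $D$ is conull and \emph{conservative} if $D$ is null. In the conservative case, $\lambda(\{g\mid gz\in B\})=\infty$ for every $B\subset Z$ and a.e.\ $z\in B$, so that no return set is relatively compact.

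\section{A shearing technique}\label{sec.shear}

All our results on type $\III_1$ and on the ergodicity of $\be$ come from the following proposition, in which $\chi$ is arbitrary.

\begin{proposition}\label{prop.shear}
Consider the action \eqref{eq.family} and an invariant subset $X_1\subset X$. If no subset of $X_1\times\R$ has bounded returns, then every invariant $F\in L^\infty(X_1\times\R)$ is independent of the $\R$-variable.
\end{proposition}

For $\om,\om'\in\Hh$, we write $\om_\theta=\om\cos\theta+\om'\sin\theta$. We first record a differentiation lemma.

\begin{lemma}\label{lem.lebesgue}
Let $\Phi$ be a bounded Borel map from $X$ to a separable Banach space. Put
$$\Delta_n(\om,y)=\Bigl(n\int_0^{1/n}\int_{\Hh}\|\Phi(\om_\theta,y)-\Phi(\om,y)\|^2\,\rd\mu(\om')\,\rd\theta\Bigr)^{1/2}.$$
Then $\Delta_n\to0$ a.e.
\end{lemma}
\begin{proof}
For each $(\om,\om',y)$, almost every real number is a Lebesgue point of $\theta\mapsto\Phi(\om_\theta,y)$. The rotations of $\Hh\times\Hh$ form a flow that preserves $\mu\times\mu$. By Fubini's theorem, $0$ is therefore a Lebesgue point for a.e.\ $(\om,\om',y)$. Now integrate over $\om'$ and use dominated convergence.
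\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.shear}]
Assume that $F$ is invariant and depends on $r$. Extend $F$ by zero to $X\times\R$. After a convolution in $r$ and a rescaling, $F$ is a bounded Borel function that is $1$-Lipschitz in $r$ and still depends on $r$. For each $g$ and a.e.\ $x = (\om,y)$, we have
\begin{equation}\label{eq.inv}
F(gx,r+\Om(g,\om))=F(x,r)\quad\text{for all } r\in\R .
\end{equation}
The derivative $\partial_rF$ is nonzero on a non-null set. We thus find $0<\eps<a<1/2$, $M>0$ and a non-null $A\subset X_1\times[-M,M]$ such that, for both signs,
\begin{equation}\label{eq.varies}
|F(x,r\pm a)-F(x,r)|\geq2\eps\quad\text{for all }(x,r)\in A .
\end{equation}
Apply Lemma \ref{lem.lebesgue} to $\Phi:X\to C([-M-1,M+1]):\Phi(x)=F(x,\cdot)$. By Egorov's theorem, we may assume that $\Delta_n(x)\to0$ uniformly for $(x,r)\in A$.

Let $g$ be in the return set of $A$, with $c_g\neq0$. By Fubini's theorem, we can pick $(x,r)=(\om,y,r)\in A$ with $(gx,r'):=g(x,r)\in A$ such that \eqref{eq.inv} holds at $x$, and at $(\om_\theta,y)$ for a.e.\ $(\theta,\om')$. We also take $\om$ in a conull subspace on which $\pih(g)$ and $\langle\,\cdot\,,c_{g^{-1}}\rangle$ are linear. Put
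$$z=\langle\om,c_{g^{-1}}\rangle\quad\text{and}\quad n=\bigl\lceil\max\{\|c_g\|,|z|^{1/2}\}\bigr\rceil .$$
Let $\theta$ be uniformly distributed on $[0,1/n]$, and let $\om'$ be independent of $\theta$ with law $\mu$. Consider the random variable
$$S=\Om(g,\om_\theta)-\Om(g,\om)=\langle\om',c_{g^{-1}}\rangle\sin\theta-z(1-\cos\theta).$$
By \eqref{eq.inv}, we have $F(\om_\theta,y,r-S)=F(g\om_\theta,gy,r')$ and $F(x,r)=F(gx,r')$. On the event $E=\{\,\bigl||S|-a\bigr|<\eps\,\}$, we have $|S|\leq 1$, and \eqref{eq.varies} gives
\begin{equation}\label{eq.compare}
\eps\leq|F(x,r-S)-F(x,r)|\leq\|\Phi(\om_\theta,y)-\Phi(x)\|+\|\Phi(g\om_\theta,gy)-\Phi(gx)\| .
\end{equation}
Now observe that
$$g\om_\theta=(g\om)\cos\theta+\om''\sin\theta\quad\text{where}\quad\om''=\pih(g)\om'+t\tan(\theta/2)\,c_g .$$
Given $\theta$, the law of $\om''$ is $\mu_\zeta$ with $\|\zeta\|\leq\theta\|c_g\|\leq1$, so its density has $L^2$-norm at most $2$. Integrating \eqref{eq.compare} and using the Cauchy--Schwarz inequality, we get
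\begin{equation}\label{eq.small}
\eps\,\PP(E)\leq\Delta_n(x)+2\Delta_n(gx).
\end{equation}

Since $A$ does not have bounded returns, we can let $g$ run through a sequence with $\|c_g\|\to\infty$. Then $n\to\infty$, and $\PP(E)\to0$ by \eqref{eq.small}. Along a subsequence, $\|c_g\|/n\to p_1$ and $z/n^2\to p_2$, where $\max\{p_1,|p_2|\}=1$. Hence $S$ converges in law to
$$S_\infty=p_1U\cN-\tfrac12p_2U^2,$$
where $U$ is uniform on $[0,1]$ and $\cN$ is an independent standard Gaussian variable. Whether or not $p_1=0$, the support of the law of $|S_\infty|$ contains $[0,1/2]$, and thus contains $a$. So $\liminf\PP(E)>0$, a contradiction.
\end{proof}

\section{Sets with bounded returns}

We now show that a set with bounded returns can only come from a proper action of a locally compact group. Call a subset of $H$ \emph{$R$-separated} if distinct points have distance greater than $R$. Let $N_R(S)$ be the supremum of the cardinalities of $R$-separated subsets of $\{c_g\mid g \in G, \|c_g\|\leq S\}$.

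\begin{lemma}\label{lem.packing}
Assume that the action \eqref{eq.family}, with $\chi=0$, admits a set $A$ with bounded returns. Then there is an $R>0$ such that $N_R(S)<\infty$ for all $S$. If $t=0$, there is moreover a $C>0$ with $N_R(S)\leq CS$ for all $S\geq1$.
\end{lemma}
\begin{proof}
Let $R$ bound $\|c_g\|$ on the return set of $A$. If $\|c_g-c_k\|>R$, then $gA$ and $kA$ are disjoint. Write $X_M=X\times[-M,M]$. We may assume that $A\subset X_M$. Take $L>0$ with $m(X_M)/L^2\leq m(A)/2$. When $\|c_g\|\leq S$, Chebyshev's inequality shows that at least half of the mass of $gA$ lies in $X_{M+LS+tS^2/2}$. So
$$N_R(S)\leq 2\,m(X_{M+LS+tS^2/2})/m(A). \qedhere$$
\end{proof}

\begin{lemma}\label{lem.K}
If $K\neq\emptyset$, then $K$ is a closed invariant affine subspace, and $\cG$ is locally compact and acts properly on $K$. If there is an $R$ such that $N_R(S)<\infty$ for all $S$, then $K\neq\emptyset$.
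\end{lemma}
\begin{proof}
Put $G_S=\{g\in G\mid\|c_g\|\leq S\}$. Then $x\in K$ if and only if all the sets $G_Sx$ are totally bounded. This condition is preserved by $G$, by affine combinations and by limits. Since $G_S$ is symmetric, the Arzel\`a--Ascoli theorem shows that its image in $\Isom(K)$ is relatively compact. This proves the first statement.

For $x\in H$, let $d(x)$ be the supremum of $\limsup_n\|x_n-y\|$ over all sequences $x_n\in Gx$ that converge weakly to some $y\in H$. Then $d$ is invariant and $K=\{x\mid d(x)=0\}$. If $u_n\to u$ weakly, then $\limsup_n\|u_n-u\|\leq\limsup_n\|u_n\|$. Applied to subsequences of $g_nx-g_nx'$, this gives $d(x)\leq d(x')+\|x-x'\|$.

Assume that $N_R(S)<\infty$ for all $S$. If $x_n\to y$ weakly and $\|x_n-y\|\to\rho>R$, then $(x_n)$ is bounded and has an $R$-separated subsequence. So $d(0)\leq R$, and $d$ is finite and continuous.

Let $d(x)=\rho>0$. Take $x_n=g_nx\to y$ weakly such that $\|x_n-y\|\to\rho_1$ with $\rho_1^2\geq3\rho^2/4$. We claim that $d(y)\leq\rho/2$. Suppose that $k_jy\to z$ weakly and $\|k_jy-z\|\to\rho_2$. For fixed $j$ and $n\to\infty$, we have
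$$k_jx_n\to k_jy\ \text{ weakly},\qquad\|k_jx_n-z\|^2\to\rho_1^2+\|k_jy-z\|^2 .$$
So for $n_j$ growing fast enough, $k_jx_{n_j}\to z$ weakly and $\|k_jx_{n_j}-z\|^2\to\rho_1^2+\rho_2^2$. Hence $\rho_1^2+\rho_2^2\leq\rho^2$, which proves the claim.

For large $n$, the point $x'=g_n^{-1}y$ thus satisfies $d(x')\leq d(x)/2$ and $\|x'-x\|\leq2d(x)$. Iterating, we obtain a Cauchy sequence whose limit belongs to $K$.
\end{proof}

\begin{lemma}\label{lem.down}
Let $\cG\actson H$ be a proper affine isometric action of a locally compact group, and let $G\to\cG$ be a homomorphism with dense image. Let $\cG\actson Z$ be nonsingular and $G\actson(Y,\eta)$ pmp. If $G\actson Z\times Y$ admits a set $A$ with bounded returns, then $\cG\actson Z$ is not conservative.
\end{lemma}
\begin{proof}
Let $R$ bound $\|c_g\|$ on the return set of $A$. Take $\eps>0$ such that $B=\{z\in Z\mid\eta(A_z)>\eps\}$ is non-null. Suppose that $g_1,\dots,g_n\in G$ satisfy $\|c_{g_i}-c_{g_j}\|>R$ for $i\neq j$, and that $B'=\bigcap_ig_iB$ is non-null. The sets $g_iA$ are disjoint, and their fibers over $B'$ have measure greater than $\eps$. So $n<1/\eps$, and we can choose such a family with $n$ maximal.

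If $g\in G$ is in the return set of $B'$, then $gg_1B\cap B'$ is non-null. By maximality, $\|c_{gg_1}-c_{g_i}\|\leq R$ for some $i$, so that $\|c_g\|\leq R+2\max_i\|c_{g_i}\|$. The return set of $B'$ in $\cG$ is open, so by density it satisfies the same bound. It is thus relatively compact.
\end{proof}

\section{Krieger type of Gaussian actions}

We will deduce Theorem \ref{thm.main} from its version for proper actions.

\begin{theorem}\label{thm.proper}
Let $\al:\cG\actson H$ be a proper affine isometric action of a locally compact group. Let $G\to\cG$ be a homomorphism with dense image and $G\actson Y$ a pmp action. Fix $t>0$ and let $G$ act diagonally on $\Hh\times Y$ through $\alh^t$. Exactly one of the following holds.
\begin{enumerate}
\item The Maharam extension of $\alh^t$ is conservative, and $G\actson\Hh\times Y$ is of type $\III_1$.
\item The action $\alh^t$ is dissipative, and $G\actson\Hh\times Y$ is semifinite.
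\item The action $\alh^t$ is conservative with dissipative Maharam extension, and $G\actson\Hh\times Y$ is of type $\III_0$.
\end{enumerate}
Case 1 holds if $t<t_\diss(\al)$, case 2 holds if $t>t_\diss(\al)$, and case 3 does not occur if $\cG$ is unimodular.
\end{theorem}

We fix $\al:\cG\actson H$ as in the theorem and prove four lemmas. Define the homomorphism $\delta:\cG\to(0,\infty)$ by $\int f(k^{-1}g)\,\rd\lambda(g)=\delta(k)\int f\,\rd\lambda$.

Call $\psi:\R\to(0,\infty)$ \emph{admissible} if $\log\psi$ is Lipschitz and $\int\psi(s)e^{-s}\,\rd s<\infty$. In that case, for $x\in H$, the function $\psi(r+\ell_x(\om))$ is integrable for the invariant measure $m$ of the Maharam extension. By \eqref{eq.ell}, its translate by $g$ is $\psi(r+\ell_{gx}(\om))$. Put
\begin{equation}\label{eq.D}
D(\psi,x)=\Bigl\{\om\in\Hh\Bigm|\int_\cG\psi\bigl(\ell_{gx}(\om)-\ell_x(\om)\bigr)\,\rd\lambda(g)<\infty\Bigr\}.
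\end{equation}
By \eqref{eq.hopf} and the Lipschitz condition, the dissipative part of the Maharam extension of $\alh$ is $D(\psi,x)\times\R$, for every admissible $\psi$ and every $x$. The dissipative part of $\alh$ itself is $D(\exp,x)$, again for every $x$.

\begin{lemma}\label{lem.zeroone}
The action $\alh$ is either conservative or dissipative. The same holds for its Maharam extension.
\end{lemma}
\begin{proof}
Take $\psi=\exp$ for the first statement, and the admissible function $\psi(s)=\log(1+e^{2s})$ for the second. Both are convex and increasing. Up to null sets, $D=D(\psi,x)$ is invariant and independent of $x$. So $\phi(x)=\mu_x(D)$ is a $\cG$-invariant function on $H$. It is G\^ateaux differentiable, with
$$\langle\nabla\phi(x),\xi\rangle=\int_D\langle\om-x,\xi\rangle\,\rd\mu_x(\om).$$

Fix $x$ and put $v=\nabla\phi(x)$. Up to an additive constant depending on $g$, the argument of $\psi$ in \eqref{eq.D} is $\langle\om,gx-x\rangle$. We work inside the conull Borel linear subspace of those $\om$ for which this series converges for a.e.\ $g$. This subspace contains $H$, and $D(\psi,x)$ becomes a convex Borel subset of it. Since Gaussian measures are log-concave \cite{Bor74}, the function $\phi$ is log-concave. So $\phi\geq\phi(x)$ on the segment from $x$ to $gx$, and therefore
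$$\langle v,gx-x\rangle\geq0\quad\text{for all }g\in\cG .$$
As $\psi$ is increasing, it follows that $D(\psi,x)-sv\subset D(\psi,x)$ for all $s\geq0$. Hence $\phi(x-sv)\geq\phi(x)$. Differentiating at $s=0$ gives $-\|v\|^2\geq0$.

So $\nabla\phi=0$ everywhere. Then $1_D-\phi(0)$ is orthogonal to all $e^{\ell_x}$, and $1_D$ is constant.
\end{proof}

The claim in the next proof is a variant of Maharam's argument \cite{Mah64}.

\begin{lemma}\label{lem.maharam}
Assume that the Maharam extension of $\alh$ is dissipative. Then $\alh^t$ is dissipative for all $t>1$. If $\cG$ is unimodular, then also $\alh$ is dissipative.
\end{lemma}
\begin{proof}
Let $\cG\actson Z$ be any nonsingular action, with a real valued cocycle $\Om$, and let $B\subset Z$ be non-null. Put
$$T(z,s)=\lambda(\{g\in\cG\mid gz\in B,\ \Om(g,z)>s\}).$$
We claim that if $T(z,s)<\infty$ for a.e.\ $z\in B$ and all $s\in\R$, the action is not conservative. Otherwise, for a.e.\ $z\in B$, the function $T(z,\cdot)$ decreases from $+\infty$ to $0$, so that $u(z)=\sup\{s\mid T(z,s)\geq1\}$ is finite. By right invariance, $T(kz,s)=T(z,s+\Om(k,z))$. So $\Om(k,z)=u(z)-u(kz)$ when $z,kz\in B$. Take $n$ such that $B'=\{z\in B\mid|u(z)|\leq n\}$ is non-null. For a.e.\ $z\in B'$, we get $\lambda(\{g\mid gz\in B'\})\leq T(z,-2n-1)<\infty$, contradicting conservativeness.

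Fix $t>1$. Since $s\mapsto\min\{1,e^{ts}\}$ is admissible, we have
\begin{equation}\label{eq.min}
\int_\cG\min\{1,e^{t\ell_{c_g}(\om)}\}\,\rd\lambda(g)<\infty\quad\text{for a.e.\ }\om .
\end{equation}
If $\cG$ is unimodular, we may replace $g$ by $g^{-1}$ in \eqref{eq.min}. By \eqref{eq.ell}, the claim then applies to $\alh$ with $B=\Hh$, and $\alh$ is dissipative by Lemma \ref{lem.zeroone}.

In general, let $\cG$ act by $\alh^t$ and put $\rho_g=\rd(g\mu)/\rd\mu=e^{\ell_{tc_g}}\leq e^{t\ell_{c_g}}$. Take a non-null set $B$ on which the integral in \eqref{eq.min} is bounded. Then
$$\varphi(g)=\int_{B\cap gB}\min\{1,\rho_g\}\,\rd\mu$$
is $\lambda$-integrable. It is the total mass of the infimum of the measures $\mu|_B$ and $g(\mu|_B)$, so $\varphi(g)=\varphi(g^{-1})$. Hence
$$\int_B\int_\cG1_B(g\om)\min\{1,\rho_{g^{-1}}(\om)\}\,\rd\lambda(g)\,\rd\mu(\om)<\infty .$$
The claim applies to the cocycle $\log\rho_{g^{-1}}$, and $\alh^t$ is dissipative by Lemma \ref{lem.zeroone}.
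\end{proof}

\begin{lemma}\label{lem.diss}
If $\alh$ is dissipative, it is semifinite. If it is moreover ergodic, then $\dim H<\infty$.
\end{lemma}
\begin{proof}
For $x\in H$, the function $Z_x=\int e^{\ell_{gx}}\,\rd\lambda(g)$ is finite a.e. By \eqref{eq.ell}, we have $Z_x(k\om)=\delta(k)e^{-\Om(k,\om)}Z_x(\om)$. Let $u(\om)$ be the smallest median of $g\mapsto\ell_{c_g}(\om)$ for the probability measure $Z_0(\om)^{-1}e^{\ell_{c_g}(\om)}\rd\lambda(g)$. Again by \eqref{eq.ell}, $u(k\om)=u(\om)-\Om(k,\om)$. So $e^u\mu$ is invariant.

Assume that $\alh$ is ergodic and fix $x\in H$. The invariant function $Z_x/Z_0$ equals a constant $\kappa>0$. Let $\nu_{x,\om}$ be the image of $e^{\ell_{gx}(\om)}\rd\lambda(g)$ under $g\mapsto gx$. This is a finite measure on $H$ with Laplace transform $\xi\mapsto Z_x(\om+\xi)$. For a.e.\ $\om$, the Laplace transforms of $\nu_{x,\om}$ and $\kappa\nu_{0,\om}$ are finite and equal at all finitely supported rational vectors. So these measures have the same finite dimensional marginals, and are equal. They are carried by the orbits of $x$ and $0$, so these orbits coincide. Thus $\cG$ acts transitively and properly on $H$, and $H$ is locally compact.
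\end{proof}

\begin{lemma}\label{lem.free}
If $\alh$ is conservative and its Maharam extension is dissipative, then the associated flow of $\alh$ is essentially free.
\end{lemma}
\begin{proof}
Assume the contrary. There are then a non-null invariant $X_1\subset\Hh$ and an invariant measurable $a:X_1\to(0,\infty)$ such that every invariant function on $X_1\times\R$ satisfies $F(\om,r+a(\om))=F(\om,r)$. Indeed, take for $a$ the least period of the flow on its periodic orbits, and $1$ on its fixed points.

Since $s\mapsto e^s/(1+s^2)$ is admissible, for a.e.\ $\om$, the function
$$V(\om,r)=\int_\cG\frac{e^{\ell_{c_g}(\om)}}{1+(r+\ell_{c_g}(\om))^2}\,\rd\lambda(g)$$
is finite, positive and continuous in $r$. Both $V(\om,r)/V(\om,0)$ and its inverse are at most $2(1+r^2)$. By \eqref{eq.ell},
$$V(k\om,r+\Om(k,\om))=\delta(k)e^{-\Om(k,\om)}V(\om,r).$$
For each $s \in \Q$, the ratio $V(\om,r+s)/V(\om,r)$ is thus invariant, hence $a(\om)$-periodic on $X_1$. So $V(\om,r+a(\om))/V(\om,r)$ does not depend on $r$. By the polynomial bounds, it equals $1$.

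Therefore $W(\om)=\sup_rV(\om,r)$ is finite on $X_1$, and $W(k\om)=\delta(k)e^{-\Om(k,\om)}W(\om)$. Consider now the action \eqref{eq.family} with $t=1$ and $\chi=-\log\delta$. The function $r+\log W(\om)$ on $X_1\times\R$ is invariant for this action. By Proposition \ref{prop.shear}, $X_1\times\R$ contains a set with bounded returns. But in the coordinates $(\om,r+\log W(\om))$, the action is the product of $\alh|_{X_1}$ and the trivial action on $\R$, which preserves an equivalent probability measure. By Lemma \ref{lem.down}, $\alh$ is not conservative, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.proper}]
There are admissible functions $\psi\leq\exp$, so a dissipative $\alh^t$ has a dissipative Maharam extension. By Lemma \ref{lem.zeroone}, exactly one of the three conditions on $\alh^t$ holds. The last sentence of the theorem follows from Lemma \ref{lem.maharam}. To determine the types, we may assume that $t=1$.

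In case 1, Lemma \ref{lem.down} shows that $\Hh\times Y\times\R$ has no subset with bounded returns. Proposition \ref{prop.shear} then gives type $\III_1$. Case 2 follows from Lemma \ref{lem.diss}.

In case 3, the associated flow of $G\actson\Hh\times Y$ has the associated flow of $\cG\actson\Hh$ as a factor. So it is essentially free by Lemma \ref{lem.free}. Suppose that $G$ preserves a $\sigma$-finite measure with density $e^u$ on a non-null invariant set $X_1\subset\Hh\times Y$. Since $\Hh\times\R$ is a countable union of sets with bounded returns, $X_1\times\R$ contains a set with bounded returns. In the coordinates $(x,r+u(x))$, the group acts trivially on the factor $\R$. Lemma \ref{lem.down}, applied with $Y\times\R$ in place of $Y$, now contradicts the conservativeness of $\alh$. So the action is of type $\III$, and thus of type $\III_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
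The set $K$ is rescaled when $c$ is rescaled. If $K=\emptyset$, Lemmas \ref{lem.packing} and \ref{lem.K} show that for every $t>0$ and every pmp action $G\actson Y$, the Maharam extension $\Hh\times Y\times\R$ has no subset with bounded returns. So $\alh^t$ is of stable type $\III_1$ by Proposition \ref{prop.shear}.

If $K\neq\emptyset$, we may assume that $0\in K$. Then $\alh^t$ is the product of $G\actson\Kh$ and the pmp Gaussian action on $\widehat{K^\perp}$. We apply Theorem \ref{thm.proper} to $\gamma$ and to the pmp actions $\widehat{K^\perp}\times Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.ergodic}]
Suppose that there is a finite dimensional invariant affine subspace, and move the origin into it. The product of its Lebesgue measure and the Gaussian measure of its orthogonal complement is invariant. Conversely, if $\alh$ is ergodic and semifinite, we are in case 2 of Theorem \ref{thm.main}. Then $\widehat\gamma$ is ergodic and dissipative, so $\dim K<\infty$ by Lemma \ref{lem.diss}. If $G$ is nilpotent, then $\cG$ is nilpotent, hence unimodular. The remaining statements follow from Theorems \ref{thm.main} and \ref{thm.proper}.
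\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.mixing}]
Weak mixing for $t<t_\diss(\al)$ is part of \cite[Theorem C]{AIM19}. If $\al$ is proper, apply Theorem \ref{thm.proper}. Otherwise, take $g_n\to\infty$ with $c_{g_n}$ bounded. For $x,y\in K$, the sequence $\pi(g_n)(x-y)$ is relatively compact and weakly null, so $x=y$. Since there is no fixed point, $K=\emptyset$, and Theorem \ref{thm.main} applies.
\end{proof}

\section{\boldmath An ergodic Gaussian action of type $\III_0$}

Our proof of Theorem \ref{thm.III0} is modeled on the infinite products of type $\III_0$ with weights $(\frac12,\frac1{2q_n},\dots,\frac1{2q_n})$ and rapidly increasing $q_n$; compare \cite{AW68}. We first construct Gaussian building blocks with a similar behavior. We then twist their product to make it ergodic.

Let $q$ be a prime. The balls of $\Q_q$ are the vertices of a tree $\T$, in which every vertex $v$ has one parent $p(v)$ and $q$ children. Write $d$ for the tree distance and $o=\Z_q$. Define the height $h(v)\in\Z$ by $h(o)=0$ and $h(p(v))=h(v)+1$. The group $\cA_q=\Q_q\rtimes\Z$ of maps $x\mapsto q^nx+b$ acts transitively and properly on $\T$. We normalize the right Haar measure such that $\lambda(\{g\mid go=v\})=q^{h(v)}$.

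For $M\geq1$, let $\cA_q^M$ act on $\T^M$. We still write $o$ for the base point, and $h$ for the sum of the heights. Then $h(g):=h(go)$ is a homomorphism. Denote by $L$ the stabilizer of $o$, which is compact and open.

\begin{lemma}\label{lem.block}
Let $q$ be a prime, $0<\eps\leq1/100$ and $\sigma_0>0$. There are an $M\geq1$ and a proper affine isometric action of $\cB=\cA_q^M$ with the following properties.
\begin{enumerate}
\item It is the direct sum of a sequence of actions that each have a fixed point. We have $c_g=0$ for $g\in L$, and $\|c_g\|\geq\sigma_0$ for $g\notin L$.
\item The function $Z=\int_\cB e^{\ell_{c_g}}\,\rd\lambda(g)$ satisfies $1\leq Z<\infty$ a.e., and $\mu(Z\geq2)\geq\eps/2$.
\item There is a set $A$ with $\mu(A)\geq1-7\eps^{3/2}$ such that every $g\notin L$ in its return set satisfies $|h(g)|=1$, and $|\ell_{c_g}|\geq\log(q\eps)$ a.e.\ on $A\cap gA$.
\end{enumerate}
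\end{lemma}
\begin{proof}
We start with one copy of $\cA_q$ and a parameter $s>0$. The kernel $2^{-d(v,w)}$ on a tree is positive definite. So there is an orthogonal representation with an equivariant map $f_0$ on $\T$ satisfying $\langle f_0(v),f_0(w)\rangle=s\,2^{-d(v,w)}$. Then $\|f_0(v)-f_0(w)\|^2$ equals $s$ if $d(v,w)=1$, and is at least $3s/2$ if $d(v,w)\geq2$.

Put $a=(96\log q)^{1/2}$. For $i\geq1$ and $n=2^i$, define the equivariant map
$$f_i:\T\to\ell^2(\T):f_i(v)=a\sum_{j=0}^{2n}\Bigl(1-\frac{|j-n|}{n}\Bigr)\delta_{p^j(v)} .$$
If $d(v,w)=1$, then $\|f_i(v)-f_i(w)\|^2=2a^2/n$. If $4n\leq d(v,w)<8n$, the two supports are disjoint, and
$$\|f_i(v)-f_i(w)\|^2\geq4a^2n/3\geq16\,d(v,w)\log q .$$
So $c_g=(f_i(go)-f_i(o))_{i\geq0}$ is a well defined proper cocycle, and each of its components is a coboundary. If $d(o,go)=1$, then $\|c_g\|^2=\sigma^2:=s+2a^2$.

For $v=go$, define the random weight $w_v=q^{h(v)}e^{\ell_{c_g}}$. There are at most $2q^j$ vertices at distance $j$ from $o$. Hence, with $C$ independent of $s$,
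\begin{equation}\label{eq.far}
\sum_{d(o,v)\geq2}\int w_v^{1/2}\,\rd\mu=\sum_{d(o,v)\geq2}q^{h(v)/2}e^{-\|c_g\|^2/8}\leq Ce^{-3s/16}.
\end{equation}
In particular, $\sum_vw_v<\infty$ a.e.

We now let $s\to\infty$. Put $\kappa=\PP(\cN\geq\sigma/2)$, with $\cN$ standard Gaussian. This has order $s^{-1/2}e^{-s/8}$, so \eqref{eq.far} is $o(\kappa)$. For a neighbor $v$ of $o$ and fixed $u>0$,
$$\mu(w_v\geq u)=\PP\Bigl(\cN\geq\frac\sigma2+\frac{\log(uq^{-h(v)})}{\sigma}\Bigr)\sim\kappa\,u^{-1/2}q^{h(v)/2}.$$
The sum of $q^{h(v)/2}$ over the neighbors of $o$ is $2\sqrt q$.

Take the product of $M=\lceil\eps/(\kappa\sqrt q)\rceil$ copies of this action. Property 1 holds for large $s$. For $v\in\T^M$, the weight $w_v$ is the product of the weights of its coordinates, and $Z=\sum_vw_v$. The probability that the parent of $o$ has weight at least $1$ in one of the $M$ trees tends to $1-e^{-\eps}>\eps/2$. Since $w_o=1$, property 2 follows.

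Let $m_i$ be the largest weight of a vertex different from $o$ in the $i$-th tree. The $m_i$ are independent. By the estimates above and Markov's inequality, $\limsup_{s}M\mu(m_i\geq u)\leq2\eps u^{-1/2}$. Let $A$ be the set on which none of the following happens.
\begin{itemize}
\item In some tree, a vertex at distance at least $2$ from $o$ has weight at least $1$.
\item We have $m_i\geq1/\eps$ for some $i$.
\item We have $m_i\geq1$ and $m_j\geq\eps$ for some $i\neq j$.
\end{itemize}
These events have probability at most $o(1)$, $2\eps^{3/2}+o(1)$ and $4\eps^{3/2}+o(1)$. So $\mu(A)\geq1-7\eps^{3/2}$ for large $s$.

Let $\om\in A$ and $v\in\T^M\setminus\{o\}$ with $w_v(\om)\geq1$. Some nontrivial coordinate of $v$ has weight at least $1$. This coordinate is a neighbor of $o$ and has weight less than $1/\eps$. Any other nontrivial coordinate would have weight less than $\eps$, so there is none. Thus $|h(v)|=1$ and $w_v(\om)\leq1/\eps$.

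Finally, let $g\notin L$. For a.e.\ $\om\in A\cap gA$, we have $w_{go}(\om)\,w_{g^{-1}o}(g^{-1}\om)=1$, so one of the two factors is at least $1$. Hence $|h(g)|=1$ and $\eps\leq w_{go}(\om)\leq1/\eps$. This gives property 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.III0}]
Put $\eps_n=1/(100n)$. For primes $q_n$ that we choose inductively in step 1, Lemma \ref{lem.block} with $\sigma_0=n$ provides groups $L_n\subset\cB_n$, affine isometric actions, functions $Z_n$ and sets $A_n$. We call this the $n$-th block. Define
$$\cG_n=\prod_{k\leq n}\cB_k\times\prod_{k>n}L_k\quad\text{and}\quad\cG=\bigcup_{n\geq0}\cG_n .$$
Then $\cG$ is locally compact, each $\cG_n$ is open, and $\cG_0$ is compact.

Enumerate the direct summands of all blocks as $(E_m)_{m\geq1}$, in an order fixed in advance, such that $E_m$ belongs to a block $k(m)\leq m$. Denote by $\pi_m$ the linear part of the action on $E_m$, and by $b_m$ a fixed point. Put $\Lambda=\bigoplus_{n\geq1}\Z/2\Z$. For $1\leq j\leq\infty$, let $\tau_j:\cG\to\Lambda$ be the homomorphism whose $n$-th coordinate is $h(g_n)\bmod2$ if $n\geq j$, and $0$ if $n<j$. Denote by $\varrho$ the regular representation of $\Lambda$.

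Let $J=(J_m)$ be any sequence with $m<J_m\leq\infty$. Let $\cG$ act on $H_m=E_m\otimes\ell^2(\Lambda)$ by the affine isometries with
$$\text{linear part}\quad\pi_m(g_{k(m)})\otimes\varrho(\tau_{J_m}(g))\quad\text{and fixed point}\quad b_m\otimes\delta_0 .$$
Let $\al_J$ be the direct sum of these actions, on $H=\bigoplus_mH_m$. We call $\al_J$ untwisted if all $J_m=\infty$. The restriction of $\al_J$ to $\cG_n$ only depends on the numbers $\min\{J_m,n+1\}$ with $m<n$. It agrees with the untwisted action on all $H_m$ with $m\geq n$. In particular, $\al_J$ is well defined and continuous, and $\cG_n$ acts without twist on the blocks $k\geq n$. The action of each $\cG_n$ is proper, and $\|c_g\|\geq n$ for $g\in\cG_n\setminus\cG_{n-1}$. So $\al_J$ is proper.

For the untwisted action, $\int_{\cG_n}e^{\ell_{c_g}}\,\rd\lambda(g)=Z_1\cdots Z_n$. This is finite, and tends to infinity a.e.\ by the Borel--Cantelli lemma, since $\sum_n\eps_n=\infty$. A summand with a fixed point contributes a pmp factor to the Gaussian action. By \eqref{eq.hopf}, changing finitely many such summands affects neither conservativeness nor dissipativity. So $\cG_n\actson\Hh$ is dissipative for all $J$ and $n$, while $\cG\actson\Hh$ is conservative whenever only finitely many $J_m$ are finite.

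\medskip\noindent
{\bf Step 1. The primes $q_n$ can be chosen such that for every $J$, the Maharam extension of $\alh_J$ is dissipative.}

Assume that the blocks $k<n$ have been chosen. The group $\cG_n$ will act on $H_{<n}=\bigoplus_{k(m)<n}H_m$ through its quotient $\cB_1\times\cdots\times\cB_{n-1}\times\Z/2\Z$. As $J$ varies, only finitely many actions of this quotient appear, and they do not depend on the blocks $k\geq n$. By the argument above, they are proper and their Gaussian actions are dissipative. By Lemma \ref{lem.diss}, each preserves a measure $e^u\mu$. Take $C_n\geq0$ such that for each of them, $B_n=\{|u|\leq C_n\}$ has measure at least $1-2^{-n-1}$. Then choose $q_n$ with $\log(q_n\eps_n)\geq2C_n+3$.

Fix $J$ and view $A_n$ and $B_n$ as subsets of $\Hh$. The set $A=\bigcap_n(A_n\cap B_n)$ is non-null, because $\sum_n(7\eps_n^{3/2}+2^{-n-1})<1$. Let $g\in\cG_n\setminus\cG_{n-1}$ with $n\geq1$. On $A\cap gA$, the function $\ell_{c_g}$ is the sum of two terms. The term from $H_{<n}$ has absolute value at most $2C_n$, and the term from the $n$-th block has absolute value at least $\log(q_n\eps_n)$. So $|\ell_{c_g}|\geq3$ on $A\cap gA$. The return set of $A\times[-1,1]$ in the Maharam extension is therefore contained in $\cG_0$. We conclude by Lemma \ref{lem.zeroone}.

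\medskip\noindent
{\bf Step 2. There is a $J$, with all $J_m$ finite, such that $\alh_J$ is conservative.}

Given finite $J_1,\dots,J_{m-1}$, the action associated with $(J_1,\dots,J_{m-1},\infty,\infty,\dots)$ is conservative. So for this action, there is an $n_m\geq m$ with
\begin{equation}\label{eq.large}
\mu\Bigl(\int_{\cG_{n_m}}e^{\ell_{c_g}}\,\rd\lambda(g)\geq m\Bigr)\geq1-\frac1m .
\end{equation}
Choose a finite $J_m$ larger than $n_m$ and than $J_1,\dots,J_{m-1}$. The choices of $J_m,J_{m+1},\dots$ do not change the action of $\cG_{n_m}$. So the resulting $\al=\al_J$ satisfies \eqref{eq.large} for all $m$, and $\alh$ is conservative.

\medskip\noindent
{\bf Step 3. The action $\alh$ is ergodic.}

We use the argument of \cite[Theorem 2.3]{SW81}, as in \cite{AIM19,DL20}. Let $F\in L^\infty(\Hh)$ be invariant and fix $m$. Write $\Hh=\widehat{H_m}\times X'$, and let $\nu$ be the invariant Gaussian measure on $\widehat{H_m}$ centered at $b_m\otimes\delta_0$. The map
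$$f:\Hh\to L^2(\widehat{H_m},\nu)\ominus\C1:f(\om_m,x')=F(\cdot,x')-\int F(\cdot,x')\,\rd\nu$$
is equivariant for the Koopman representation $U$. Assume that $f\neq0$. We then find a vector $\xi\neq0$ and an $N$ such that
$$B=\{\|f-\xi\|<\|\xi\|/3\}\cap\bigcap_{n\geq N}A_n$$
is non-null. Every $g$ in the return set of $B$ satisfies $|\langle U(g)\xi,\xi\rangle|\geq\|\xi\|^2/3$.

This return set is not contained in any $\cG_n$, because $\cG_n$ acts dissipatively and $\cG$ acts conservatively. So it contains elements $g^{(j)}\in\cG_{r_j}\setminus\cG_{r_j-1}$ with $r_j\to\infty$. By Lemma \ref{lem.block}.3, for large $j$, the $r_j$-th coordinate of $\tau_{J_m}(g^{(j)})$ is nonzero. Thus the linear part of $g^{(j)}$ tends to $0$ weakly on $H_m$. Hence $U(g^{(j)})\to0$ weakly, a contradiction.

So for every $m$, the function $F$ does not depend on the $\widehat{H_m}$-coordinate. By Kolmogorov's zero-one law, $F$ is constant.

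\medskip

The countable metabelian group $G=\bigoplus_n(\Z[1/q_n]\rtimes\Z)^{M_n}$, where $\cB_n=\cA_{q_n}^{M_n}$, is dense in $\cG$. Its action on $\Hh$ is ergodic by step 3. It is of type $\III_0$ by steps 1 and 2 and Theorem \ref{thm.proper}.
\end{proof}

\section{Skew product actions}

To prove Theorem \ref{thm.skew}, it remains to exploit the linear bound in Lemma \ref{lem.packing}.

\begin{lemma}\label{lem.linear}
Let $\cG\actson H$ be a proper affine isometric action of a locally compact group, with weakly mixing linear part. If there are $R,C>0$ such that $N_R(S)\leq CS$ for all $S\geq1$, then $\cG$ is an increasing union of compact open subgroups.
\end{lemma}
\begin{proof}
Fix $\rho\geq\max\{R,1\}$. The set $B=\{g\in\cG\mid\|c_g\|\leq\rho\}$ is a compact symmetric neighborhood of $e$. It suffices to show that the subgroup generated by $B$ is compact. Assume that it is not. For every $n$, there is then a geodesic $g_j=s_1\cdots s_j$, $0\leq j\leq2n$, for the word metric given by $B$. The $n+1$ points $c_{g_{2j}}$ are $R$-separated and have norm at most $2\rho n$. By homogeneity, every ball of radius $2\rho n$ centered on the orbit of $0$ contains $n+1$ points of this orbit that are $R$-separated.

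For $n\geq C$, the bound on $N_R$ also provides a $g=g_j$ with $\|c_g\|\geq n/C$. We have
$$\|c_g\|^2=\sum_{i=1}^j\langle\pi(g_{i-1})^{-1}c_g,c_{s_i}\rangle=\sum_{i=1}^j\langle c_{g_{i-1}^{-1}g}-c_{g_{i-1}^{-1}},c_{s_i}\rangle .$$
So there are $x_n$ in the orbit of $0$ and $y_n\in c(B)$ with $\|x_n\|\leq2\rho n$ and $|\langle x_n,y_n\rangle|\geq n/(4C^2)$. Since $c(B)$ is compact, a subsequence of $x_n/n$ converges weakly to a vector $v\neq0$.

Let $0<\eps<1$, and take $k_1,\dots,k_l\in\cG$ with $\|\pi(k_i)v-\pi(k_j)v\|>5\eps\rho$ for $i\neq j$. Along our subsequence, $k_ix_n/n\to\pi(k_i)v$ weakly. So for large $n$, the points $k_ix_n$ have norm at most $3\rho n$ and mutual distances greater than $4\eps\rho n+R$. The ball of radius $2\eps\rho n$ around each of them contains at least $\eps n$ orbit points that are $R$-separated. Hence $l\eps n\leq N_R(5\rho n)\leq5C\rho n$, which bounds $l$. Thus $\pi(\cG)v$ is totally bounded, contradicting weak mixing.
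\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.skew}]
Statement 1 trivially implies statement 2.

$2\Rightarrow3$. Take an ergodic pmp action $G\actson Y$ whose product with $\be$ is not ergodic. Since $\pi$ is weakly mixing, the pmp action $G\actson\Hh\times Y$ is ergodic. So some invariant function on $\Hh\times Y\times\R$ depends on the $\R$-variable. Proposition \ref{prop.shear}, with $t=0$, provides a set with bounded returns. By Lemmas \ref{lem.packing} and \ref{lem.K}, $K\neq\emptyset$, and we may assume that $0\in K$.

By Lemma \ref{lem.down}, the skew product $\cG\actson\Kh\times\R$ is not conservative. Its dissipative part is invariant under $\cG$ and under the translations of $\R$. Since $\pi|_K$ is weakly mixing, it is conull. Lemmas \ref{lem.packing} and \ref{lem.linear}, applied to $\gamma$, show that $\cG$ is an increasing union of compact open subgroups.

$3\Rightarrow1$. Assume that $0\in K$. Take a non-null $A\subset\Kh\times\R$ whose return set is relatively compact, hence contained in a compact open subgroup $L$. Let $x\in K$ be fixed by $L$. The function $r+\langle\om,x\rangle$ is $L$-invariant and its level sets are null. Cutting $A$ at a suitable level, we obtain non-null sets $A_1,A_2$ with $gA_1\cap A_2$ null for all $g\in\cG$. So the factor $\Kh\times\R$ of $\be$ is not ergodic.

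Finally, if statement 3 holds, every finitely generated subgroup of $G$ is mapped into a compact subgroup of $\cG$, and so has a fixed point. This proves the last assertion.
\end{proof}

By \cite[Proposition 9.6]{MV20}, a countable dense subgroup of a noncompact increasing union of compact open subgroups has a weakly mixing representation and a cocycle that is not a coboundary for which $\be$ is not ergodic. Together with Theorem \ref{thm.skew}, this describes exactly the groups to which the conjecture of \cite{LLS01} extends.

\begin{corollary}
For a countable group $G$, the following are equivalent.
\begin{enumerate}
\item The skew product $\be$ is ergodic whenever $\pi$ is weakly mixing and $c$ is not a coboundary.
\item There is no homomorphism with dense image from $G$ to a noncompact locally compact group that is an increasing union of compact open subgroups.
\end{enumerate}
\end{corollary}

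\begin{thebibliography}{AIM19}

\bibitem[AIM19]{AIM19} Y. Arano, Y. Isono and A. Marrakchi, Ergodic theory of affine isometric actions on Hilbert spaces. \emph{Geom. Funct. Anal.} {\bf 31} (2021), 1013--1094. Numbering as in arXiv:1911.04272.

\bibitem[AW68]{AW68} H. Araki and E. J. Woods, A classification of factors. \emph{Publ. Res. Inst. Math. Sci.} {\bf 4} (1968), 51--130.

\bibitem[AP24]{AP24} N. Avraham-Re'em and G. Peterzil, The Hopf decomposition of locally compact group actions. arXiv:2406.17137.

\bibitem[Bor74]{Bor74} C. Borell, Convex measures on locally convex spaces. \emph{Ark. Mat.} {\bf 12} (1974), 239--252.

\bibitem[DL20]{DL20} A. I. Danilenko and M. Lema\'nczyk, Ergodic cocycles of IDPFT systems and nonsingular Gaussian actions. arXiv:2006.08567.

\bibitem[LLS01]{LLS01} M. Lema\'nczyk, E. Lesigne and D. Skrenty, Multiplicative Gaussian cocycles. \emph{Aequationes Math.} {\bf 61} (2001), 162--178.

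\bibitem[Mah64]{Mah64} D. Maharam, Incompressible transformations. \emph{Fund. Math.} {\bf 56} (1964), 35--50.

\bibitem[MV20]{MV20} A. Marrakchi and S. Vaes, Nonsingular Gaussian actions: beyond the mixing case. \emph{Adv. Math.} {\bf 397} (2022), 108190. Numbering as in arXiv:2006.07238.

\bibitem[Rat83]{Rat83} M. Ratner, Horocycle flows, joinings and rigidity of products. \emph{Ann. of Math.} {\bf 118} (1983), 277--313.

\bibitem[SW81]{SW81} K. Schmidt and P. Walters, Mildly mixing actions of locally compact groups. \emph{Proc. London Math. Soc.} {\bf 45} (1982), 506--518.

\end{thebibliography}

\end{document}
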